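\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{lemma*}{Lemma}

\newcommand{\Tick}{\textnormal{\textsc{Tick}}}
\newcommand{\Search}{\textnormal{\textsc{Search}}}
\newcommand{\Locate}{\textnormal{\textsc{Locate}}}
\newcommand{\Update}{\textnormal{\textsc{Update}}}
\newcommand{\Query}{\textnormal{\textsc{Query}}}
\newcommand{\res}{\mathsf{resume}}
\newcommand{\done}{\mathsf{done}}
\newcommand{\val}{\mathit{val}}
\newcommand{\task}{\mathit{task}}

\title{Optimal counting with read/write registers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We study how many steps $n$ asynchronous processes need to maintain a
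  wait-free linearizable counter when they can only read and write registers.
  If the counter is incremented polynomially many times then $\Omega(\log n)$
  steps per operation are necessary in the worst case. The best known
  implementation, given by Aspnes, Attiya, and Censor-Hillel in 2009, takes
  $O(\log^2 n)$ steps per increment.

  The second logarithm pays for searching. Because a delayed write can erase
  newer data, each node of an aggregation tree must keep moving to fresh
  registers, and an increment has to find out where every node on its path has
  moved.

  We close the gap. We couple adjacent nodes so that neither can move more than
  a constant distance while the other stands still, at a constant worst-case
  cost per move. One search then serves a whole path. The result is a
  deterministic counter with $O(\min\{\log n + \log v, n\})$ steps per increment
  and $O(\min\{\log v, n\})$ steps per read in the worst case, where $v$ is the
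  number of increments so far. With known lower bounds, this shows that the step
  complexity of a counter that allows $m \ge n$ increments is
  $\Theta(\min\{\log m, n\})$. We obtain the same tight bound for collect
  objects.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the asynchronous shared memory model, $n$ processes communicate by reading
and writing registers. An adversary chooses which process moves next and may
stall any of them forever. The goal is to implement a shared object so that each
operation appears to take effect at one instant and finishes in few steps,
whatever the other processes do.

The counter is one of the most basic such objects. Giving each process its own
register yields a counter that can be read in $O(n)$ steps, and Jayanti, Tan,
and Toueg \cite{JTT} proved that linear cost is unavoidable in the worst case.
Their executions contain very many increments, however. Aspnes, Attiya, and
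Censor-Hillel \cite{AAC} showed that after $v$ increments a counter can be read
in $O(\min\{\log v, n\})$ steps and incremented in
$O(\min\{\log n \log v, n\})$ steps. For polynomial $v$ these bounds are
$O(\log n)$ and $O(\log^2 n)$.

That result led to polylogarithmic snapshots \cite{AACE} \cite{AC}, to counters
with $O(\log^2 n)$ amortized cost in executions of any length \cite{BHMT}, to
deterministic approximate objects \cite{HKMT}, and to lower bounds for objects
of restricted use \cite{ACAH} \cite{HK}. The lower bounds show that $O(\log n)$
is optimal for reads, and that a counter with optimal reads needs
$\Omega(\log n)$ steps per increment. To our knowledge the worst-case cost of an
increment has remained between $\log n$ and $\log^2 n$ ever since.

Logarithmic bounds are known for variants of the problem. Jayanti \cite{J}
obtains one from load-linked/store-conditional instructions. Alistarh et al.\
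\cite{AACGZ} obtain one in expectation from registers, for a randomized counter
that is monotone-consistent but not linearizable.

The difficulty with registers is the delayed write. Both \cite{AAC} and \cite{J}
place the processes at the leaves of a tree and keep a partial sum at each node.
A store-conditional fails if its data is stale, but a write always succeeds. So
in \cite{AAC} each node is a max register, a search tree in which larger values
occupy new locations. Reading a max register provably takes logarithmic time,
and an increment reads one at each of $\log n$ levels.

\paragraph{Our contributions}
We give a deterministic wait-free linearizable counter in which the product
$\log n \log v$ is replaced by the sum $\log n + \log v$. The bound holds for
every operation in every execution. For polynomially many increments, both
operations take $O(\log n)$ steps and registers of $O(\log n)$ bits suffice.

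In section \ref{sec:logs} we give each node of a tree a log, and show how to
extend logs in constant time so that the ends of adjacent logs stay linked. This
is a wait-free analogue of fractional cascading \cite{CG}. In section
\ref{sec:upper} we use the links to carry an update to the root in a constant
number of steps per level, and then turn the resulting aggregate into a
linearizable counter. In section \ref{sec:lower} we compare with the known lower
bounds, and in section \ref{sec:framework} we apply the same structure to
collect objects and to general formulas.

\paragraph{Problem definition}
There are $n \ge 2$ processes, numbered $0, \ldots, n-1$, and a collection of
atomic multi-writer registers with prescribed initial values. A step reads or
writes one register, and local computation is free. An execution is any
interleaving of the processes' steps. Its $t$th step occurs at time $t$, and the
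value of a register at time $t$ is its value after that step.

A counter has two operations, increment and read. An increment returns nothing,
and a read returns the number of earlier increments. An implementation is
\emph{linearizable} \cite{HW} if in every finite execution we can choose a point
within each finished operation, and within some of the unfinished ones, so that
the responses are correct for the order of these points. It is \emph{wait-free}
if each operation finishes in finitely many steps of its own. We write $v$ for
the number of increments invoked so far, and $\log x$ for $\log_2 \max\{2, x\}$.

\section{Coupled logs}
\label{sec:logs}

A simple defense against delayed writes is to store the successive versions of a
node in successive cells of an array, which we call a log. A slow process can
then overwrite only an old cell. The cost is that we have to search for the end
of the log.

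To shorten the search, let each cell carry a hint about where the neighboring
logs ended when the cell was made. The hint is useful as long as a neighbor
cannot run far ahead while this log stands still. So a node that is extended
often should now and then extend its neighbors. The neighbors may have to extend
their own neighbors in turn, and one extension can set off a long cascade.

We avoid cascades by extending neighbors slowly. Each cell holds a suspended
call to the extension procedure itself, aimed at a neighbor. Whoever makes the
next cell must first advance that call by one action. The suspended call may be
in the middle of advancing another suspended call, and so on to any depth, but
its next action is still a single action.

\subsection{Extending a log}

Fix a rooted ordered tree with at least two nodes, in which each node has at
most two children. The tree may be infinite. Number the neighbors of each node
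$u$ from $0$ to $\deg(u) - 1$, and note that $\deg(u) \le 3$. Also fix a monoid
with identity $e$, whose elements we will aggregate. The shared memory is as
follows.

\begin{itemize}
\item Each leaf $\ell$ has an input register $X_\ell$, initially $e$.
\item Each node $u$ has a \emph{log} of registers $L_u[0], L_u[1], \ldots$,
  called cells. A cell is either empty or holds a \emph{record}.
\item A record $R$ of node $u$ consists of a monoid element $R.\val$, an integer
  \emph{hint} $R.g_w$ for each neighbor $w$ of $u$, and a suspended call
  $R.\task$.
\item Initially $L_u[0]$ has value $e$, all hints $0$, and task $\done$. The
  other cells are empty.
\end{itemize}

The procedure that extends a log is called \Tick. It performs a sequence of
\emph{actions}, with local computation in between. A \emph{state} of a call
consists of its arguments, its program counter, its local variables, and a
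description of its next action. The state after the last action is $\done$. A
task is such a state. There are three kinds of action:

\begin{itemize}
\item Read a given register. The response is its contents.
\item Write a given value to a given register. The response is an
  acknowledgment.
\item $\res(\sigma, r)$. The response is the state that follows $\sigma$ when
  the next action of $\sigma$ has response $r$. (If $r$ has the wrong type we
  define the response arbitrarily.)
\end{itemize}

For now a register may hold an entire state, so $\res$ is a local computation.
It is convenient to count it as a step anyway. Lemma \ref{lem:words} below
removes the need for large registers.

We use one subroutine, a binary search with $b$ reads. $\Search(w, g, b)$ does
the following for $i = b-1, \ldots, 0$: read $L_w[g + 2^i]$, and if it is
nonempty add $2^i$ to $g$. It then returns $g$. The procedure $\Tick(u, j)$ is:

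\begin{enumerate}
\item Read the record $R$ in $L_u[j]$.
\item For each neighbor $w$ of $u$, set $g_w = \Search(w, R.g_w, 7)$.
\item If $u$ is a leaf, read $x$ from $X_u$. Otherwise read $L_w[g_w]$ for each
  child $w$, and let $x$ be the product of their values from left to right.
\item If $32$ divides $j$, let $w$ be neighbor number $(j/32) \bmod \deg(u)$,
  and let $\sigma$ be the initial state of $\Tick(w, g_w)$. Otherwise, if
  $R.\task = \done$, let $\sigma = \done$. Otherwise:
  \begin{enumerate}
  \item Perform the next action of $R.\task$, and let $r$ be its response.
  \item Set $\sigma = \res(R.\task, r)$.
  \end{enumerate}
\item Write the record with value $x$, hints $g_w$, and task $\sigma$ to
  $L_u[j+1]$.
\end{enumerate}

Line 4(a) is not a new kind of action. In a state that has reached line 4(a),
the description of the next action is simply a copy of the one in $R.\task$. So
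a call performs at most $1 + 3 \cdot 7 + 2 + 2 + 1 = 27$ actions.

A process may call $\Tick(u, j)$ only when $L_u[j]$ is nonempty, and it may not
write to the logs in any other way. It may abandon a call at any point. The
results of this section hold for all executions that obey these rules.

\subsection{The drift is bounded}

Several processes may write different records to the same cell, and several may
advance the same task and get different responses. We make no attempt to
reconcile them. Instead we follow one line of descent at a time.

A \emph{run} of $\Tick(u, j)$ is a sequence of times $t_0 < t_1 < \cdots < t_k$,
with $k \ge 0$, such that $L_u[j]$ is nonempty at time $t_0$ and the steps at
times $t_1, \ldots, t_k$ carry out the first $k$ actions of the call. That is,
if $\sigma_0$ is the initial state of the call, then step $t_i$ performs the
next action of $\sigma_{i-1}$, it gets some response $r_i$, and $\sigma_i =
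\res(\sigma_{i-1}, r_i)$. The run is \emph{complete} if its last step is the
action of line 5. The steps of a run may belong to different processes, and one
step may belong to many runs.

\begin{lemma}
  \label{lem:runs}
  Every write that a process performs during a call of \Tick{} is the last step
  of a complete run. At all times the nonempty cells of each log form a prefix,
  and each stored hint $g_w$ is the index of a nonempty cell of $L_w$. No run
  finds an empty cell on line 1 or line 3.
\end{lemma}

The proof is an induction that traces each copied action back to its origin, and
we give it in appendix \ref{app:runs}. From now on we identify a non-initial
record with the step that wrote it, and fix one complete run ending in that
step. We say that this run wrote the record.

Let the \emph{head} $h_u(t)$ be the largest index of a nonempty cell of $L_u$ at
time $t$, and let $\tau_u(j)$ be the first time at which $L_u[j]$ is nonempty.
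Heads never decrease, and $\tau_u(0) = 0$.

\begin{lemma}
  \label{lem:search}
  If $h_w(s) < g + 2^b$ and all reads of $\Search(w, g, b)$ occur after time
  $s$, then its result is at least $h_w(s)$.
\end{lemma}
\begin{proof}
  We claim that $h_w(s) < g + 2^{i+1}$ before iteration $i$ and $h_w(s) < g +
  2^i$ after it. If the cell read is empty then it was empty at time $s$, so
  $h_w(s) < g + 2^i$. Otherwise $g$ grows by $2^i$. At the end $h_w(s) < g + 1$.
\end{proof}

The search need not find the current head, which may have left the window long
ago. It only has to get as far as the head at time $s$.

We define the \emph{drift} of an execution to be the supremum of $h_u(t) -
h_u(s)$ over adjacent nodes $u, w$ and times $s \le t$ with $h_w(s) = h_w(t)$.

\begin{theorem}
  \label{thm:drift}
  In every execution:
  \begin{enumerate}
  \item[(a)] each record written to $L_u[j+1]$ has $g_w \ge h_w(\tau_u(j))$ for
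    all neighbors $w$ of $u$, and
  \item[(b)] the drift is less than $128$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  We prove both claims for the first $t$ steps of the execution, by induction on
  $t$. Both are trivial for $t = 0$.

  For (a), suppose that a run of $\Tick(u, j)$ writes its record at time $t$. If
  $j = 0$ then $h_w(\tau_u(j)) = 0$, so assume $j \ge 1$. The record $R$ read on
  line 1 was written earlier, so $R.g_w \ge h_w(\tau_u(j-1))$. The head of $u$
  is constant from time $\tau_u(j-1)$ through time $\tau_u(j) - 1$, and the step
  at time $\tau_u(j) < t$ does not change $L_w$. By (b),
  \[
    h_w(\tau_u(j)) \;<\; h_w(\tau_u(j-1)) + 128 \;\le\; R.g_w + 2^7.
  \]
  All steps of the run come after $\tau_u(j)$, so lemma \ref{lem:search} gives
  $g_w \ge h_w(\tau_u(j))$.

  For (b), let $u$ and $w$ be adjacent, let $s \le t$, and suppose that $h_u(t)
  \ge h_u(s) + 128$. We show that $h_w(t) > h_w(s)$. The range $h_u(s) < j \le
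  h_u(s) + 96$ contains three consecutive multiples of $32$. Choose one, $j$,
  for which line 4 of $\Tick(u, j)$ selects $w$. Then $\tau_u(j) > s$, and some
  record $R_{28}$ has been written to $L_u[j+28]$ by time $t$. For $i = 27,
  \ldots, 1$, let $R_i$ be the record of $L_u[j+i]$ that was read on line 1 by
  the run that wrote $R_{i+1}$.

  The record $R_1$ was written by a run of $\Tick(u, j)$. Its task is therefore
  the initial state of $\Tick(w, g)$, where by (a)
  \[
    g \;=\; R_1.g_w \;\ge\; h_w(\tau_u(j)) \;\ge\; h_w(s).
  \]
  For $1 \le i \le 27$ the index $j + i$ is not a multiple of $32$. So, unless
  $R_i.\task$ is $\done$, the run that wrote $R_{i+1}$ performed the next action
  of $R_i.\task$ and stored the resulting state in $R_{i+1}$. These actions
  occur in order before time $t$, and they form a run of $\Tick(w, g)$. A call
  has at most $27$ actions, so this run is complete. Its last step writes to
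  $L_w[g+1]$, and hence $h_w(t) \ge g + 1 > h_w(s)$.
\end{proof}

The two claims can support each other because the time to search a window is
logarithmic in its width, while the drift is linear in the time that a call
takes.

States can be deeply nested, but we never have to look far inside one. Call a
\emph{word} anything large enough to hold a node name, a log index, a register
address, or a monoid element. By replacing nested states with pointers we get
the following lemma, proved in appendix \ref{app:words}.

\begin{lemma}
  \label{lem:words}
  \Tick{} can be implemented with registers of $O(1)$ words, so that each call
  by a process takes $O(1)$ steps and uses $O(1)$ new registers outside the
  logs.
\end{lemma}

\paragraph{Remarks}
Linking neighboring lists so that one search serves a whole path is the idea of
fractional cascading, due to Chazelle and Guibas \cite{CG}. For lists of
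versions it appears in the persistent data structures of Driscoll, Sarnak,
Sleator, and Tarjan \cite{DSST}, and Brodal \cite{B} made the overhead of
partial persistence constant in the worst case. Those constructions are
sequential. Publishing the state of an operation so that others can advance it
is the cooperative technique of Barnes \cite{Ba}, which uses strong
synchronization primitives. Here the helpers do not have to agree on anything,
and the operation being helped is the helping procedure itself.

\section{Upper bounds}
\label{sec:upper}

We can now state the main result.

\begin{theorem}
  \label{thm:counter}
  There is a deterministic wait-free linearizable counter for $n$ processes,
  built from read/write registers, in which every increment takes
  $O(\min\{\log n + \log v, n\})$ steps and every read takes
  $O(\min\{\log v, n\})$ steps.

  If a bound $m$ on the number of increments is known in advance, then
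  increments in $O(\log n + \log m)$ steps and reads in $O(\log m)$ steps are
  possible with $(nm)^{O(1)}$ registers of $O(\log n + \log m)$ bits each.
\end{theorem}

We first build a fast object with a weak guarantee, and then choose its tree and
its monoid so that the weak guarantee is enough.

\subsection{Aggregating along a path}

To enter a log without a hint we use $\Locate(u)$. It reads $L_u[2^b]$ for $b =
0, 1, 2, \ldots$ until it finds an empty cell, and then returns $\Search(u, 0,
b)$. The result is the index of a nonempty cell, and by lemma \ref{lem:search}
it is at least the head of $u$ at the start of the call. By time $t$ the call
has taken $O(\log h_u(t))$ steps.

Our object has two operations.

\begin{itemize}
\item $\Update(\ell, x)$ writes $x$ to $X_\ell$, sets $u = \ell$ and $j =
  \Locate(\ell)$, and then repeats the following.
  \begin{itemize}
  \item Call $\Tick(u, j)$, $\Tick(u, j+1)$, and $\Tick(u, j+2)$.
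  \item If $u$ is the root, return. Otherwise let $w$ be its parent, read
    $L_u[j+3]$, set $j$ to the hint $g_w$ found there, and set $u = w$.
  \end{itemize}
\item $\Query$ sets $j = \Locate(\mathit{root})$ and returns the value in
  $L_{\mathit{root}}[j]$.
\end{itemize}

By lemma \ref{lem:runs}, each of these calls of \Tick{} starts at a nonempty
cell. The first two calls at a node play the role of the two refreshes in the
trees of Afek, Dauber, and Touitou \cite{ADT} and Jayanti \cite{J}. The third
produces a recent enough hint for the parent.

Write $X_\ell(t)$ for the value of $X_\ell$ at time $t$. Products over leaves
are taken from left to right, and only finitely many factors differ from $e$.

\begin{theorem}
  \label{thm:aggregate}
  Each \Query{} returns $\prod_\ell X_\ell(\theta_\ell)$ for some times
  $\theta_\ell$ that are no later than its end. If an \Update{} of $\ell$ wrote
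  $X_\ell$ at time $s$ and finished before the \Query{} began, then $\theta_\ell
  \ge s$.

  As long as at most $m$ updates have been invoked, all on leaves of depth at
  most $d$, each \Update{} takes $O(d + \log m)$ steps and each \Query{} takes
  $O(\log d + \log m)$ steps.
\end{theorem}
\begin{proof}
  To each record of a node $u$ we attach a time $\theta_\ell$ for every leaf
  $\ell$ in the subtree of $u$. For an initial record all of these times are
  $0$. For any other record of a leaf, the time is that of the read on line 3 of
  the run that wrote it. Any other record of an internal node inherits the times
  of the records read on line 3. By induction, the value of a record is the
  product of the $X_\ell(\theta_\ell)$, and its times are no later than the time
  it was written. This gives the first claim.

  Now fix an \Update{} that writes $X_\ell$ at time $s$. For a node $u$ on the
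  path from $\ell$ to the root, call an index \emph{safe at $u$} if every record
  ever held by $L_u$ at that index or a larger one has $\theta_\ell \ge s$. We
  claim that when the \Update{} arrives at $u$ with index $j$, the index $j + 2$
  is safe at $u$.

  At the leaf we have $j \ge h_\ell(s)$. So every run of $\Tick(\ell, i)$ with
  $i \ge j + 1$ takes all of its steps after time $s$, and $j + 2$ is safe.

  Suppose that the claim holds at $u$, and that the \Update{} moves to the
  parent $w$ with index $j'$. Since $j'$ is a hint in $L_u[j+3]$, theorem
  \ref{thm:drift}(a) gives $j' \ge h_w(\tau_u(j+2))$. Consider any record
  written to $L_w[i+1]$ with $i \ge j' + 1$. Then $\tau_w(i) > \tau_u(j+2)$, and
  by theorem \ref{thm:drift}(a) again this record has
  \[
    g_u \;\ge\; h_u(\tau_w(i)) \;\ge\; j + 2.
  \]
  It inherits $\theta_\ell$ from a record in $L_u[g_u]$, so $\theta_\ell \ge s$.
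  Thus $j' + 2$ is safe at $w$.

  When the \Update{} finishes, the root has a nonempty cell at a safe index. A
  later \Query{} reads that cell or one beyond it, which proves the second
  claim.

  An \Update{} makes at most $3(d+1)$ calls of \Tick, and each call writes at
  most two cells. So no head exceeds $6(d+1)m$, and \Locate{} takes $O(\log d +
  \log m)$ steps. The rest of an \Update{} takes $O(d)$ steps.
\end{proof}

\subsection{The counter}
\label{sec:counter}

Like the counter of \cite{AAC}, ours publishes its value in a \emph{max
register}. Reading a max register returns the largest value written to it so
far, or $0$ if there is none. We need only one, and we take it from \cite{AAC}.

\begin{fact}
  \label{fact:max}
  There is a deterministic wait-free linearizable max register, built from
  read/write registers, in which reading or writing a value $z$ takes
  $O(\min\{\log z, n\})$ steps. For values in $\{0, \ldots, m\}$ there is one
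  that uses $O(m)$ one-bit registers and $O(\log m)$ steps per operation.
\end{fact}

It is not enough to sum the increments with theorem \ref{thm:aggregate} and
publish the sum. The theorem allows one query to count a stalled increment and a
later query to miss it. A new increment could then take the place of the stalled
one, and two reads on either side of the new increment would return the same
value.

To prevent this, each increment first reads the published value $c$, which we
call its \emph{tag}. We regard the increment as a job of length one that is
released at time $c$. What we publish is the time at which one machine would
finish all of the jobs that we see. A job released at time $c$ cannot fill a gap
before $c$, so it cannot take the place of an increment that was already
counted. Dhulipala, Kripner, and \v{Z}u\v{z}i\'c \cite{DKZ} use a related
packing of tags, computed from an atomic snapshot, in their jumpable counter. We
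instead order the leaves by tag, so that the finishing time becomes a product in
a monoid.

The monoid consists of the integer pairs $(k, z)$ with $0 \le k \le z$, under
\[
  (k, z) \cdot (k', z') \;=\; (k + k',\; \max\{z + k',\, z'\}).
\]
Its identity is $(0,0)$. Both ways of bracketing a triple product give the
second coordinate $\max\{z + k' + k'',\, z' + k'',\, z''\}$. A job with tag $c$
is the element $(1, c+1)$. For tags $c_1 \le \cdots \le c_k$ with $k \ge 1$, the
product of the jobs has second coordinate
\begin{equation}
  \label{eq:makespan}
  \max_i \, (c_i + 1 + k - i)
  \;=\; \max_{c \in \{c_1, \ldots, c_k\}} \big( c + |\{i : c_i \ge c\}| \big).
\end{equation}

The tree is the unbalanced search tree of Bentley and Yao \cite{BY}. It has a
path $u_0, u_1, \ldots$ that starts at the root and follows right children. The
left subtree of $u_i$ is a complete binary tree with leaves $2^i, \ldots,
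2^{i+1} - 1$. So the leaves are numbered $1, 2, \ldots$ from left to right, and
leaf $\ell$ has depth $2 \lfloor \log_2 \ell \rfloor + 1$.

Besides the tree we use a max register $M$, a flag $F$, and a register $N_p$ for
each process $p$, all initially $0$. A read returns the value of $M$. An
increment by process $p$ does the following.

\begin{enumerate}
\item Read the tag $c$ from $M$.
\item \emph{Announce} the increment by writing to $N_p$ the number of increments
  that $p$ has invoked.
\item Call $\Update(cn + p + 1, (1, c+1))$ and then set $(k, z) = \Query$. If
  these two calls together have not finished after $n$ steps, abandon them and
  write $1$ to $F$.
\item Read $F$. If it is $1$, read $N_0, \ldots, N_{n-1}$ and let $z$ be their
  sum.
\item Write $z$ to $M$.
\end{enumerate}

We call an increment \emph{slow} if it reads $1$ from $F$, and \emph{fast} if it
reads $0$. A fast increment has finished both of its calls on line 3. The only
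purpose of $F$ and the $N_p$ is to cap the cost at $O(n)$.

\subsection{Linearizability}

Since $M$ is linearizable, we may treat each operation on it as a single step.
Let $s_k$ be the first time at which $M$ is at least $k$. We need two lemmas,
one saying that the published values are not too large and one saying that they
are not too small.

\begin{lemma}
  \label{lem:large}
  No increment writes to $M$ a value larger than the number of increments
  announced so far. Moreover, if $M$ reaches a value of at least $k \ge 1$, then
  at least $k$ increments with tags less than $k$ are announced before time
  $s_k$.
\end{lemma}

\begin{lemma}
  \label{lem:small}
  Let $a \ge 0$ be an integer, and let $J$ be a finite nonempty set of finished
  increments whose tags are all at least $a$. Then some member of $J$ writes a
  value of at least $a + |J|$ to $M$.
\end{lemma}

Both are proved in appendix \ref{app:values}. The idea of the first is that in
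\eqref{eq:makespan} the term $c$ is accounted for by increments with tags below
$c$, while the other term counts only tags of at least $c$. The idea of the
second is that some member of $J$ sees all of the others.

Now fix a finite execution, and let $\mu$ be the final value of $M$. The
\emph{deadline} of a finished increment is the value it wrote to $M$. The
deadline of an announced but unfinished increment is $\infty$. We fill
\emph{slots} $k = 1, \ldots, \mu$ in order by the classical earliest-deadline
rule \cite{G}. Among the announced increments that have a tag less than $k$ and
no slot yet, slot $k$ goes to one with the smallest deadline. By lemma
\ref{lem:large} there is always a candidate.

We claim that each finished increment gets a slot no larger than its deadline.
Suppose that one with deadline $z \le \mu$ does not. Let $a$ be the last of the
slots $1, \ldots, z$ whose holder has a deadline greater than $z$, or let $a =
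0$ if there is no such slot. Let $J$ consist of our increment and the holders of
slots $a+1, \ldots, z$. All members of $J$ have deadlines at most $z$, and so
are finished. All have tags at least $a$, since a member with a smaller tag
would have been preferred for slot $a$. By lemma \ref{lem:small} one of them has
a deadline of at least $a + |J| = z + 1$, a contradiction.

We linearize the holder of slot $k$ at time $s_k$, breaking ties by slot. This
time is after its line 1, because its tag is less than $k$. If the holder is
finished then this time is no later than its line 5, because it wrote a value of
at least $k$. We linearize each finished read at its read of $M$, and we omit
all other operations. A read that returns $k$ then comes after exactly the
holders of slots $1, \ldots, k$. So the counter is linearizable.

\subsection{The cost}

By lemma \ref{lem:large}, all tags and all values written to $M$ are at most
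$v$. By fact \ref{fact:max}, reads and lines 1 and 5 take $O(\min\{\log v, n\})$
steps.

Every updated leaf has depth $O(\log n + \log v)$. By theorem
\ref{thm:aggregate}, line 3 takes $O(\log n + \log v)$ steps, and by
construction it takes at most $n + 1$. Line 4 takes one step for a fast
increment and $n + 1$ steps for a slow one. But a slow increment exists only
after some increment has spent $n$ steps on line 3, and from then on $n =
O(\log n + \log v)$. This proves the first part of theorem \ref{thm:counter}.

For the second part we use the bounded max register of fact \ref{fact:max} and
the implementation of lemma \ref{lem:words}. We cut the tree off after the first
$u_i$ whose left subtree reaches leaf $(m+1)n$, which leaves $O(nm)$ nodes.
There are $O(m \log(nm))$ calls of \Tick{} in all, so each log and each process
needs only $O(m \log(nm))$ registers. A word then has $O(\log n + \log m)$ bits.
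This completes the proof of theorem \ref{thm:counter}.

\section{Lower bounds}
\label{sec:lower}

The lower bounds that match theorem \ref{thm:counter} are already known. Both
apply to deterministic implementations from read/write registers of any size.
Call a counter \emph{$m$-limited} if it has to be correct only in executions
with at most $m$ increments. The first bound is from Aspnes, Censor-Hillel,
Attiya, and Hendler \cite{ACAH}, extending \cite{JTT} and \cite{AAC}.

\begin{fact}
  \label{fact:lower}
  Every wait-free linearizable $m$-limited counter has an operation that takes
  $\Omega(\min\{\log m, n\})$ steps in some execution. The same bound holds for
  wait-free collect objects that allow $m$ stores.
\end{fact}

When $m \ge n$ we have $\log n + \log m = O(\log m)$, so theorem
\ref{thm:counter} settles the complexity.

\begin{corollary}
  For all $m \ge n$, the deterministic worst-case step complexity of a wait-free
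  linearizable $m$-limited counter from read/write registers is
  $\Theta(\min\{\log m, n\})$.
\end{corollary}

The corollary concerns the more expensive of the two operations. The second
bound, due to Hendler and Khait \cite{HK}, concerns increments specifically.

\begin{fact}
  If the reads of a wait-free linearizable counter take $O(\log n)$ steps, then
  its increments take $\Omega(\log n)$ steps in the worst case. This holds even
  if only polynomially many increments are allowed.
\end{fact}

So for polynomially many increments, no counter with reads as fast as ours has
asymptotically faster increments. We do not claim that the term $\log n$ is
needed when $m$ is much smaller than $n$.

\section{Coupled logs as a framework}
\label{sec:framework}

Theorems \ref{thm:drift} and \ref{thm:aggregate} are not specific to counting.
We end with two other uses, and with a problem that they do not solve.

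\subsection{Collect objects}

A collect object lets each process store a value, and lets any process collect
the values of all processes. For each process $p$, a collect must return the
value of a store by $p$ that began before the collect ended. This store must be
no older than the last store by $p$ that finished before the collect began. If
there is no such finished store, the collect may also return nothing for $p$.
With at most $m$ stores, the snapshot of Aspnes, Attiya, Censor-Hillel, and
Ellen \cite{AACE} gives a collect object with $O(\log^2 m \log n)$ steps per
store and $O(\log m)$ steps per collect.

\begin{corollary}
  For all $m \ge n$, the deterministic worst-case step complexity of a wait-free
  collect object that allows $m$ stores is $\Theta(\min\{\log m, n\})$, when
  registers may be of any size.
\end{corollary}
\begin{proof}
  Use a balanced tree with one leaf per process and the monoid of lists under
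  concatenation. To store $x$, process $p$ updates its leaf with the one-element
  list containing $(p, x)$. A collect is a \Query. By theorem
  \ref{thm:aggregate} this is correct and takes $O(\log m)$ steps per operation.
  If $\log m > n$, use one register per process instead. The lower bound is fact
  \ref{fact:lower}.
\end{proof}

\subsection{General formulas}

For a finite tree, the proof of theorem \ref{thm:aggregate} does not use the
monoid laws. Each internal node may apply its own function on line 3 of \Tick,
provided that its initial record holds the value of its subformula on the
initial inputs. So any formula of depth $d$ and fan-in two can be maintained
under $m$ updates in $O(d + \log m)$ steps per operation. A query evaluates the
formula on inputs that are each at least as recent as the updates that finished
before it began. The formula need not be monotone.

The inputs seen by a query need not have been present at the same time, though,
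and two queries may see incomparable sets of updates. For the counter we could
repair this because increments are interchangeable. The updates of an atomic
snapshot are not. We leave open whether a snapshot that allows polynomially many
updates can be built from registers with $O(\log n)$ steps per operation.

\appendix

\section{Every write has a run, lemma \ref{lem:runs}}
\label{app:runs}

\begin{lemma*}
  Every write that a process performs during a call of \Tick{} is the last step
  of a complete run. At all times the nonempty cells of each log form a prefix,
  and each stored hint $g_w$ is the index of a nonempty cell of $L_w$. No run
  finds an empty cell on line 1 or line 3.
\end{lemma*}

\begin{proof}
  We use induction on time, with one more claim:
  \begin{quote}
    ($*$) The task of a record written at time $t$ is either $\done$ or the
    final state $\sigma_k$ of a run with $t_k \le t$.
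  \end{quote}
  All claims hold at time $0$. Assume that they hold before time $t$. In
  particular, only records have been written to cells, so no nonempty cell has
  become empty.

  Consider any run that ends by time $t$. Its line 1 reads a nonempty cell by
  the definition of a run. Each $g_w$ that it computes is either a hint stored
  earlier or an index at which its search found a nonempty cell. So $L_w[g_w]$
  is nonempty from then on, and in particular on line 3.

  The other claims need proof only if step $t$ is a write that a process
  performs during a call of \Tick. Then $t$ is the last step of at least one
  run, namely the one formed by the steps of that call. Among the runs whose
  last step is $t$, choose a run $\rho$ whose first step is earliest. A write
  occurs only on line 4(a) or line 5.

  Suppose that step $t$ is the action of line 4(a) in $\rho$. Then it is the
  next action of $R.\task$, where $R$ is the record read by the first step of
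  $\rho$. This task is not $\done$, so by ($*$) it is the final state of a run
  $\rho'$ that ends before the first step of $\rho$. The run $\rho'$ has at
  least one step, because the first action of a call is a read. Appending $t$ to
  $\rho'$ gives a run that ends at $t$ and has an earlier first step than
  $\rho$, contrary to our choice.

  So $\rho$ is a complete run of some $\Tick(u, j)$, and step $t$ writes a
  record to $L_u[j+1]$. Since $L_u[j]$ is nonempty, the nonempty cells still
  form a prefix. We saw above that the new hints point to nonempty cells.

  It remains to check ($*$) for the new task $\sigma$, which we may assume is
  not $\done$. If $32$ divides $j$ then $\sigma$ is the initial state of
  $\Tick(w, g_w)$, and the run with $t_0 = t$ and no steps will do. Otherwise
  $\sigma = \res(R.\task, r)$. As before, $R.\task$ is the final state of a run
  $\rho'$ that ends before the first step of $\rho$. The step of $\rho$ on line
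  4(a) performs the next action of $R.\task$ and gets response $r$. Appending
  that step to $\rho'$ gives a run that ends before time $t$ in state $\sigma$.
\end{proof}

\section{Small registers, lemma \ref{lem:words}}
\label{app:words}

\begin{lemma*}
  \Tick{} can be implemented with registers of $O(1)$ words, so that each call
  by a process takes $O(1)$ steps and uses $O(1)$ new registers outside the
  logs.
\end{lemma*}

\begin{proof}
  Give each process an array of registers that only it writes. When a process
  creates a state, either as an initial state on line 4 or as the response to a
  $\res$, it writes the state to the next unused register of its array.
  Everywhere else the state is represented by the address of that register. We
  reserve one address for $\done$. The state of a process's own call stays in
  its local memory.

  A record now consists of a monoid element, at most three indices, and an
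  address. A response is a record, the mark of an empty cell, a monoid element,
  an acknowledgment, or an address. The description of an action consists of its
  kind, an address, and at most one record or response. A state consists of $u$,
  $j$, a program counter, a constant number of variables of these types, and the
  description of one action. So each of these things takes $O(1)$ words, however
  deep the original nesting was.

  To perform $\res(\sigma, r)$, a process reads the state at address $\sigma$,
  supplies the response $r$, and executes local code up to the next action. It
  describes that action but does not perform it. Along the way it may have to
  store one initial state for line 4, or read the state at address $R.\task$ in
  order to copy its next action for line 4(a). It then stores the resulting
  state. This takes $O(1)$ steps and involves no recursion. A process executing
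  line 4 of its own call likewise needs one extra write or read.

  A state is stored before its address is used, and it is never changed. So an
  address denotes the same state to every process at all times. Take any
  execution of this implementation, replace addresses by the states they denote,
  delete the accesses to the new arrays, and place each $\res$ at the point
  where it returns. The result is an execution of the procedure in section
  \ref{sec:logs}, with the same accesses to the logs and inputs in the same
  order.
\end{proof}

\section{Published values, lemmas \ref{lem:large} and \ref{lem:small}}
\label{app:values}

\begin{lemma*}
  No increment writes to $M$ a value larger than the number of increments
  announced so far. Moreover, if $M$ reaches a value of at least $k \ge 1$, then
  at least $k$ increments with tags less than $k$ are announced before time
  $s_k$.
\end{lemma*}

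\begin{proof}
  If the first claim holds for the write at time $s_k$, then at least $k$
  increments are announced before $s_k$. Each of them read $M$ before $s_k$, and
  so has a tag less than $k$. Thus the second claim holds for as long as the
  first does.

  We prove the first claim by induction over the writes to $M$. A slow increment
  writes a sum of earlier values of the $N_p$, which is at most the number of
  announcements.

  A fast increment writes the second coordinate $z$ of the result of a \Query.
  Leaf $cn + p + 1$ holds either $(0,0)$ or $(1, c+1)$, and it holds the latter
  only after process $p$ has announced an increment with tag $c$. Leaves with
  smaller tags lie to the left. So by theorem \ref{thm:aggregate} the result is
  the product, in order of tags, of the jobs of a set $S$ of announced
  increments. The set $S$ is nonempty because the increment's own leaf
  contributes. By \eqref{eq:makespan}, there is a tag $c$ of a member of $S$
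  such that $z$ is $c$ plus the number of members of $S$ with tags at least $c$.
  The value $c$ was read from $M$ earlier. By induction, at least $c$ announced
  increments have tags less than $c$. These are distinct from the members of $S$
  just counted, so at least $z$ increments have been announced.
\end{proof}

\begin{lemma*}
  Let $a \ge 0$ be an integer, and let $J$ be a finite nonempty set of finished
  increments whose tags are all at least $a$. Then some member of $J$ writes a
  value of at least $a + |J|$ to $M$.
\end{lemma*}

\begin{proof}
  First suppose that $J$ has a slow member. Let $I$ be the member of $J$ that is
  announced last. We claim that some slow member reads all of the $N_p$ after
  $I$ is announced. If $I$ is slow then $I$ itself does. If $I$ is fast then $F$
  was still $0$ at some time after $I$ was announced, and every slow increment
  reads $F$, and then the $N_p$, later than that.

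  The sum computed by this slow member counts every increment announced no later
  than $I$. These include all of $J$. If $a \ge 1$ then $s_a$ precedes line 1 of
  $I$, so by lemma \ref{lem:large} they also include $a$ increments with tags
  less than $a$, none of which is in $J$. The sum is therefore at least $a +
  |J|$.

  Next we check that different increments use different leaves. A finished
  increment with tag $c$ writes at least $c + 1$ to $M$. For a slow increment
  this is the case just proved, with $|J| = 1$. For a fast one it follows from
  theorem \ref{thm:aggregate} and \eqref{eq:makespan}, since its \Query{} sees
  $(1, c+1)$ at its own leaf. So the tags of each process strictly increase, and
  no leaf is used twice.

  Now suppose that all members of $J$ are fast. Take the member whose \Update{}
  finishes last. Its \Query{} begins after all of the updates of $J$ have
  finished. By theorem \ref{thm:aggregate}, the product it returns includes the
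  $|J|$ jobs of $J$. Taking $c$ in \eqref{eq:makespan} to be the smallest tag in
  $J$ shows that this member writes at least $c + |J| \ge a + |J|$.
\end{proof}

\end{document}
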